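\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\title{The Synchronization Threshold In High Dimensions\\ And On Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
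In the problem known as ``synchronization'' in statistics, and as the ``Nishimori line'' in physics,
the vertices of a graph carry hidden group elements and each edge reports a noisy version of their
ratio. In the binary case the labels are signs, and each report has correlation $\theta$ with the truth.

The critical correlation on $\Z^d$ has been expected to approach the Kesten--Stigum value
$\theta^2=1/(2d-1)$ as $d$ grows. The lower bound was known, but the available estimators use oriented
paths, which cannot work below $\theta^2=1/d$. We prove that
$\theta_c^2=1/(2d-1)+\Theta(d^{-3})$, and we attain the upper bound in polynomial time.

We also prove that the threshold tends to the Kesten--Stigum value on transitive graphs of
superpolynomial growth as the girth grows, and that every transient transitive graph carries random
paths with exponential intersection tails. Consequently, every compact group can be synchronized on such
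a graph at low noise, and the XY model on a transitive graph breaks its symmetry at low temperature if
and only if the graph is transient.
\end{abstract}

\section{Introduction}

\subsection{The synchronization problem}

\begin{definition}[Synchronization]
Let $G=(V,E)$ be a graph, let $\K$ be a compact group of unitary matrices whose Haar measure has mean
zero, and let $\theta\in(0,1]$. Give the vertices independent Haar-distributed labels $\sigma_v$.
Give the edges independent noise variables $Z_{uv}=Z_{vu}^{-1}\in\K$ with $\E Z_{uv}=\theta I$,
independent of the labels. The observations are $Y_{uv}=\sigma_uZ_{uv}\sigma_v^{-1}$.
The \emph{binary model} is the case $\K=\{1,-1\}$.
\end{definition}

Suppose that $G$ is infinite, fix a vertex $o$, and write $B_r(o)$ for the ball of radius $r$ around it.
We say that \emph{reconstruction is possible} if
\begin{equation}\label{eq:recon}
 \inf_r\ \E\big\|\E[\sigma_o\mid Y,\sigma_{V\setminus B_r(o)}]\big\|^2>0 .
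\end{equation}
In the binary model this property is monotone in $\theta$, and $\theta_c(G)$ denotes its threshold.
On $\Z^d$ one also studies the more demanding task of \emph{weak recovery}. There, no labels are
revealed, and the observations in a large box must be turned into a labelling correlated with $\sigma$.

\subsection{Synchronization beyond trees}

On the $\Delta$-regular tree, the binary threshold is the Kesten--Stigum bound
$\theta_c^2=1/(\Delta-1)$; see~\cite{EKPS}. On graphs with cycles, the main tool for lower bounds is
the information-percolation inequality of Abbe and Boix-Adser\`a~\cite{AB} (see also Polyanskiy and
Wu~\cite{PW}). In the binary model, for any vertex $u$ and set $S$,
\begin{equation}\label{eq:perc}
 \E\big[\E[\sigma_u\mid Y,\sigma_S]^2\big]\le
 \P[u\text{ is connected to }S\text{ in bond percolation with parameter }\theta^2].
\end{equation}
Thus $\theta_c(G)^2\ge p_c(G)\ge1/(\Delta-1)$ for every $\Delta$-regular graph.

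Upper bounds have been much less precise. Abbe, Massouli\'e, Montanari, Sly and
Srivastava~\cite{AMMSS} showed that at low noise, signs can be synchronized on $\Z^d$ for $d\ge2$ and
general compact groups for $d\ge3$. Garban and Spencer~\cite{GS} developed the method into a proof of
continuous symmetry breaking. For $d\ge3$ both works average the observations along oriented paths.
Two independent oriented paths share their first $k$ edges with probability at least $d^{-k}$, so such
an average has unbounded variance when $\theta^2<1/d$. This misses the lower bound by a factor of two.
El Alaoui~\cite{ElAlaoui} records the expectation that in high dimensions the lattice has asymptotically
the same threshold as the tree.

\begin{conjecture}\label{conj}
As $d\to\infty$, $(2d-1)\,\theta_c(\Z^d)^2\to1$.
\end{conjecture}

On general transitive graphs, even the qualitative picture has been incomplete. The method
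of~\cite{AMMSS,GS} needs a random infinite path such that the number of edges shared by two independent
copies has an exponential tail. Benjamini, Pemantle and Peres~\cite{BPP} named this property and
established it on $\Z^3$; on $\Z^d$ with $d\ge4$ it goes back to an argument of Kesten in~\cite{CD}.
Benjamini and Schramm~\cite{BS} established it on the Heisenberg group, the other basic case of polynomial
growth. For exponential growth one can use a subtree~\cite{Lyons}. As far as we know, the case of
intermediate growth has remained open.

\begin{question}\label{q}
Does every transient transitive graph carry random paths with exponential intersection tails?
Can every compact group be synchronized on it at low noise?
\end{question}

\subsection{Notation}

Graphs are simple, connected and locally finite. \emph{Transitive} means infinite and vertex-transitive.
For such a graph $\vol(r)=|B_r(o)|$, and the growth is \emph{superpolynomial} if $\vol$ is not bounded by
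a polynomial. A \emph{path} is a sequence of vertices in which consecutive ones are adjacent. It is a
\emph{trail} if it repeats no edge, and \emph{self-avoiding} if it repeats no vertex. We write $|\gamma|$
for its length and $|\gamma\cap\gamma'|$ for the number of distinct edges common to two paths, which we
call their \emph{overlap}. For $k\times k$ matrices, $\langle A,A'\rangle=\frac1k\re\tr(A^*A')$, and
$\|\cdot\|$ is the associated norm.

On a $\Delta$-regular graph with $\Delta\ge3$ we put $q=\Delta-1$. The non-backtracking walk $X$ takes a
uniform first step, and then always chooses uniformly among the $q$ edges other than the one just used.
Its law from $x$ is $\P_x$, and $p_t(x,y)=\P_x[X_t=y]=p_t(y,x)$. We often use that, given
$X_0,\dots,X_s$, the future of the walk has density at most $\Delta/q\le3/2$ with respect to $\P_{X_s}$.

\section{Our results}

Our first theorem proves Conjecture~\ref{conj} and finds the order of the correction.

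\begin{theorem}\label{thm:lattice}
There are constants $0<c<C$ such that for all sufficiently large $d$,
\[
 \frac1{2d-1}+\frac c{d^3}\le\theta_c(\Z^d)^2\le\frac1{2d-1}+\frac C{d^3}.
\]
\end{theorem}

The new part is the upper bound. The lower bound is~\eqref{eq:perc} together with the expansion
$p_c(\Z^d)=\frac1{2d-1}+\frac52(2d)^{-3}+O(d^{-4})$ of Hara and Slade~\cite{HS}.
We do not determine the coefficient of $d^{-3}$ in $\theta_c^2$.

The tree also gives the right answer at fixed degree and large girth. No expansion is needed.

\begin{theorem}\label{thm:girth}
Let $G_n$ be $\Delta$-regular transitive graphs of superpolynomial growth whose girths tend to infinity.
Then $\theta_c(G_n)^2\to1/(\Delta-1)$.
\end{theorem}

Some growth assumption is necessary here, because graphs of linear growth have $\theta_c=1$.
Finally, we answer Question~\ref{q}.

\begin{theorem}\label{thm:transient}
Every transient transitive graph $G$ carries a random infinite self-avoiding path with exponential
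intersection tails. Moreover, there is $\theta_0(G)<1$ such that reconstruction is possible for every
group $\K$ and every noise with $\theta\ge\theta_0(G)$.
\end{theorem}

\subsection{Proof strategy}

We follow the plan by which Mossel, Neeman and Sly~\cite{MNS} reached the Kesten--Stigum bound in the
stochastic block model. They multiply the observations along long non-backtracking paths, sum over the
paths, and bound a second moment. The self-avoiding paths behave as they would on a tree. The difficulty
comes from rare dense spots, or \emph{tangles}, which dominate the moments unless they are removed.

For a fixed graph, the relevant second moment is the following quantity.

\begin{definition}
For a probability measure $\mu$ on trails and $w\in(0,1]$, let
\[
 \calE_w(\mu)=\iint w^{-|\gamma\cap\gamma'|}\,d\mu(\gamma)\,d\mu(\gamma').
\]
\end{definition}

For the non-backtracking walk on a tree, this is finite exactly when $qw>1$. On $\Z^d$, random walks do
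not work for any $w<1$. Two walks can both fill up a box of side $R$ at a cost of roughly
$\exp(-R^{d-2})$, and then their overlap has order $R^d$ (compare~\cite{KMSS}). So in our setting the
tangles belong to the path, and we have to remove them without using up its randomness.
Our main technical result says that this can be done.

\begin{theorem}\label{thm:paths}
\begin{enumerate}
\item[(a)] On every transient transitive graph there are $w<1$ and a law $\mu$ on infinite self-avoiding
paths from $o$ with $\calE_w(\mu)<\infty$.
\item[(b)] For $\Delta\ge3$ and $1/(\Delta-1)<w<1$ there is $g_0$ such that a law of this kind with
$\calE_w(\mu)<\infty$ exists on every $\Delta$-regular transitive graph of superpolynomial growth and
girth at least $g_0$.
\item[(c)] There are constants $c_0$ and $d_0$ such that for $d\ge d_0$ and $w=(1+c_0/d^2)/(2d-1)$, the
following holds with some $\kappa=\kappa(d)>0$ and all large $n$. The box $\Lambda_n=\{-n,\dots,n\}^d$
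contains a set $U$ of at least $\kappa n^d$ vertices, and for each $v\in U$ there is a law $\mu_v$ on
trails from $0$ to $v$ in $\Lambda_n$ with $\calE_w(\mu_v)\le1/\kappa$. Given edge weights $y_e$, the set
$U$ and the sums $\sum_\gamma\mu_v(\gamma)\prod_{e\in\gamma}y_e$ can be computed with $n^{O_d(1)}$
arithmetic operations.
\end{enumerate}
\end{theorem}

For (a) and (b) we run a non-backtracking walk, and take a shortcut through any ball that contains too
many of its vertices. The resulting path has polynomial growth, so a second walk soon escapes from it.
Each shortcut deletes far more than it inserts, so the overlap that shortcuts create can be charged to the
original walk. For (c), this accounting is too coarse. We instead condition pieces of length $d^2\log d$
to be tangle-free, and place them in disjoint slabs. At this length, a relative change of order $d^{-2}$
in $w$ pays for any loss that is polynomial in $d$.

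\subsection{Polynomial time algorithm}

Part (c) gives weak recovery as well as reconstruction.

\begin{theorem}\label{thm:alg}
Let $d\ge d_0$ and $\theta^2\ge(1+c_0/d^2)/(2d-1)$. In the binary model there is a randomized algorithm
that reads the observations in $\Lambda_n$, uses $n^{O_d(1)}$ arithmetic operations, and outputs signs
$\tau_v$ with
\[
 \liminf_{n\to\infty}\ \E\Big|\frac1{|\Lambda_n|}\sum_{v\in\Lambda_n}\sigma_v\tau_v\Big|>0 .
\]
\end{theorem}

By~\eqref{eq:perc}, no estimator achieves this when $\theta^2<1/(2d-1)$. Any gap between the statistical
and computational thresholds therefore has width $O(d^{-3})$ in $\theta^2$. The algorithm
of~\cite{ElAlaoui} relies on additional side information, which ours does not need. Our constants are
enormous, and the algorithm is not meant for practical use.

\subsection{Connections with spin systems and percolation}

After a change of gauge, the binary posterior is the $\pm J$ Ising model on the Nishimori
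line~\cite{Nishimori}, with a fraction $(1-\theta)/2$ of antiferromagnetic bonds. In this language,
Theorem~\ref{thm:lattice} says that the magnetization disappears when this fraction reaches
$\frac12-\frac1{2\sqrt{2d-1}}-\Theta(d^{-5/2})$.

There is also a consequence for a model without disorder. The XY model in $B_r(o)$ has angles $\phi_v$
with density proportional to $\exp(\beta\sum_{uv}\cos(\phi_u-\phi_v))$, where $\phi=0$ outside the ball
and the sum is over edges that meet the ball. It \emph{breaks its symmetry} if the mean of $\cos\phi_o$
stays bounded away from zero as $r\to\infty$. This is known to be impossible on recurrent
graphs~\cite{MS,MW}. Following a deduction of Garban and Spencer~\cite{GS}, we obtain the converse.

\begin{corollary}\label{cor:xy}
The XY model on a transitive graph breaks its symmetry for some $\beta<\infty$ if and only if the graph
is transient.
\end{corollary}

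Since $p_c\le\theta_c^2$, our results also give short proofs of two known facts about percolation.
One is that $p_c<1$ on transient transitive graphs, due to Duminil-Copin, Goswami, Raoufi, Severo and
Yadin~\cite{DGRSY}. The other is that $p_c\to1/(\Delta-1)$ in the setting of Theorem~\ref{thm:girth}.
This was proved under a uniform spectral gap in~\cite{BNP}, and in general it is a case of the locality
theorem of Easo and Hutchcroft~\cite{EH}. We do not use these results, and~\eqref{eq:perc} does not turn
them into upper bounds for $\theta_c$.

\section{The estimator and its running time}

In this section we assume Theorem~\ref{thm:paths} and deduce the other results.
For a trail $\gamma=(u_0,\dots,u_k)$, let $Y_\gamma=Y_{u_0u_1}\cdots Y_{u_{k-1}u_k}$, define $Z_\gamma$
in the same way, and write $\gamma^+=u_k$. The next computation is the one used in~\cite{AMMSS,GS}.

\begin{lemma}\label{lem:moments}
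Let $\mu$ be a finitely supported law on finite trails from $o$, and let
$T=\sum_\gamma\mu(\gamma)\theta^{-|\gamma|}Y_\gamma\sigma_{\gamma^+}$. Then
$\E\langle\sigma_o,T\rangle=1$ and $\E\|T\|^2\le\calE_{\theta^2}(\mu)$.
\end{lemma}

\begin{proof}
We have $Y_\gamma\sigma_{\gamma^+}=\sigma_oZ_\gamma$ and $\E Z_\gamma=\theta^{|\gamma|}I$, which gives the
first claim. In $Z_\gamma^*Z_{\gamma'}$, an edge that lies on only one of the trails occurs exactly once,
and averaging over it gives a factor $\theta$. What remains is unitary. Hence
$\E\langle Z_\gamma,Z_{\gamma'}\rangle\le\theta^{|\gamma|+|\gamma'|-2|\gamma\cap\gamma'|}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:lattice}, \ref{thm:girth} and~\ref{thm:transient}]
If all the trails end outside $B_r(o)$, then $T$ is a function of the data in~\eqref{eq:recon}.
By Cauchy--Schwarz, the expectation in~\eqref{eq:recon} is then at least $1/\calE_{\theta^2}(\mu)$, and
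this is at least $1/\calE_w(\mu)$ if $\theta^2\ge w$. In cases (a) and (b) of Theorem~\ref{thm:paths}, stop
the paths when they leave $B_r(o)$; this cannot increase overlaps. In case (c), take $n$ large and choose
$v\in U\setminus B_r(0)$. In each case reconstruction is possible for $\theta^2\ge w$. The lower bounds on
$\theta_c$ were explained above, and exponential tails follow from (a) by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
For $v\in U$, compute $T_v=\sum_\gamma\mu_v(\gamma)\theta^{-|\gamma|}Y_\gamma$. By
Lemma~\ref{lem:moments}, $\E[\sigma_0\sigma_vT_v]=1$ and $\E T_v^2\le1/\kappa$. Let $T'_v$ be the point of
$[-2/\kappa,2/\kappa]$ nearest to $T_v$. Since $|T_v-T_v'|\le\kappa T_v^2/2$, we have
$\E[\sigma_0\sigma_vT_v']\ge1/2$. Let $\tau_v$ be a random sign of mean $\kappa T_v'/2$ for $v\in U$, and
a uniform sign for other $v$. Then $\E[\sigma_0\sum_v\sigma_v\tau_v]\ge\kappa^2n^d/4$.
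\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xy}]
Let $G$ be transient. Take $\K=U(1)$ and $Z_{uv}=e^{i\alpha_{uv}}$, where $\alpha_{uv}$ has density
proportional to $e^{\beta\cos\alpha}$. For large $\beta$ we have $\theta\ge\theta_0(G)$. Let $\sigma'$ be a
sample from the posterior given the data in~\eqref{eq:recon}, and write $\sigma'_v=\sigma_ve^{i\phi_v}$.
Given $\sigma$ and $Z$, the angles $\phi$ vanish outside $B_r(o)$ and have density proportional to
$\exp(\beta\sum_{uv}\cos(\phi_u-\phi_v-\alpha_{uv}))$. Moreover,
$\E\cos\phi_o=\E\langle\sigma_o,\sigma_o'\rangle$ equals the expectation in~\eqref{eq:recon}.
The inequality of Messager, Miracle-Sol\'e and Pfister~\cite{MMP} states that the mean of $\cos\phi_o$
under such a density is largest when all $\alpha_{uv}$ are zero. So the XY model breaks its symmetry.

For the known direction, the bound of McBryan and Spencer~\cite{MS} says that the mean of $\cos\phi_o$ is
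at most $\exp(-f(o)+\beta\sum_{uv}(\cosh(f(u)-f(v))-1))$ for every $f$ supported in $B_r(o)$. On a recurrent
graph there are finitely supported $f$ with $f(o)$ arbitrarily large and $\sum_{uv}(f(u)-f(v))^2\le1$.
\end{proof}

\section{Combinatorial path bounds}

\subsection{Removing tangles}

Fix $\eps\in(0,1]$ and an integer $M\ge1$. For a path $\gamma$, define
\[
 \Phi(r)=(1+1/\eps)(2r+1)(1+2r/M)^{10},\qquad \psi_\gamma(y)=(1+\dist(y,\gamma)/M)^{-10}.
\]

\begin{definition}
A path is \emph{$(\eps,M)$-tangle-free} if it is self-avoiding and, for every integer $r\ge0$, has at most
$\Phi(r)$ vertices in every ball of radius $r$.
\end{definition}

\begin{lemma}\label{lem:untangle}
To every path $\omega=(\omega_0,\dots,\omega_n)$ one can assign an $(\eps,M)$-tangle-free path
$\hat\omega$ with the same endpoints, such that for every path $\gamma$,
\[
 |\gamma\cap\hat\omega|\le|\gamma\cap\omega|+\eps\sum_{t=0}^n\psi_\gamma(\omega_t).
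\]
\end{lemma}

\begin{proof}
Apply the following two moves, in any fixed way, for as long as possible. If the path is not
self-avoiding, erase a loop. If it is self-avoiding but has more than $\Phi(r)$ vertices in some $B_r(x)$,
take a shortcut: replace the segment from its first to its last visit to this ball by a path of length at
most $2r$ inside the ball. Both moves shorten the path, so the process ends at a tangle-free path
$\hat\omega$.

Now fix $\gamma$. Let the mass of a path be the sum of $\psi_\gamma$ over its vertices, with multiplicity.
By the triangle inequality, the values of $\psi_\gamma$ on a ball of radius $r$ differ by a factor of at
most $(1+2r/M)^{10}$. If a shortcut deletes a segment of mass $D$ and inserts one of mass $I$, the
definition of $\Phi$ therefore gives $D\ge(1+1/\eps)I$, that is, $I\le\eps(D-I)$. Erasing a loop does not
increase the mass. Summing over all moves, the total inserted mass is at most $\eps$ times the mass of
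$\omega$. Finally, an edge of $\gamma$ that lies in $\hat\omega$ but not in $\omega$ was inserted at some
point, and its first vertex contributed $1$ to the inserted mass.
\end{proof}

\subsection{Summing over meetings}

We use two ways of turning first moments into exponential moments. The first is Khas'minskii's lemma.

\begin{lemma}\label{lem:khas}
Let $R_t\ge0$ be adapted to $(\calG_t)$, and suppose that $\E[\sum_{t\ge s}R_t\mid\calG_s]\le K$ for all
$s$. Then $\E\exp(\sum_tR_t/(2K))\le2$.
\end{lemma}

\begin{proof}
Ordering the times and conditioning repeatedly gives $\E(\sum_tR_t)^n\le n!K^n$.
\end{proof}

The second does not lose a constant in the exponent, and so it can give sharp thresholds.

\begin{lemma}\label{lem:blocks}
Let $(\calF_j)_{j\ge0}$ be a filtration and let $F_j\ge0$ be $\calF_{j+1}$-measurable. Suppose that
$B\ge1$, $\eta\le1/(8B)$, and for all $j$,
\[
 \E[F_j\mid\calF_j]\le B,\qquad \E[F_jF_{j+1}\mid\calF_j]\le\eta,\qquad
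 \sum_{i>j}\E[F_i\mid\calF_j]\le\eta.
\]
Then $\E\prod_j(1+F_j)\le8B$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $F_j=0$ from some fixed index on. Let
$\Pi_j=\prod_{i\ge j}(1+F_i)$, and let $z<\infty$ be the least constant that bounds every
$\E[\Pi_j\mid\calF_j]$. Expand $\Pi_j$ and group the terms by their initial run of consecutive indices:
\[
 \Pi_j=\sum_{n\ge0}F_j\cdots F_{j+n-1}\Big(1+\sum_{i>j+n}F_i\Pi_{i+1}\Big).
\]
Given $\calF_{j+n}$, the bracket has mean at most $1+\eta z$. Taking factors in pairs,
$\sum_n\E[F_j\cdots F_{j+n-1}\mid\calF_j]\le(1+B)/(1-\eta)\le4B$. Hence $z\le4B+z/2$.
\end{proof}

\subsection{The spread of non-backtracking walks}

We need two published facts about a transitive graph.
\begin{itemize}
\item For every $K$ there is $r_0(K)$, independent of the graph, such that if $\vol(3r)\le K\vol(r)$ for
some $r\ge r_0(K)$, then the growth is polynomial. This is due to Breuillard, Green and Tao~\cite{BGT}
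for Cayley graphs, and to Tessera and Tointon~\cite{TT} in general.
\item Every set $S$ with $|S|\le\vol(r)/2$ has at least $|S|/(2r)$ boundary edges. This is the inequality
of Coulhon and Saloff-Coste~\cite{CSC}; see~\cite[Lemma 10.46]{LP} for transitive graphs.
\end{itemize}

\begin{lemma}\label{lem:spread}
For $\Delta\ge3$ there is $C(\Delta)$ such that on every $\Delta$-regular transitive graph of
superpolynomial growth, $\P_x[\dist(X_t,y)\le t^{1/5}]\le C(\Delta)\,t^{-13}$ for all $x,y$ and $t\ge1$.
\end{lemma}

\begin{proof}
We may assume that $t$ is large. Let $A$ be the adjacency operator and $W=(I+A/\Delta)/2$, so that
$0\preceq W\preceq I$. We begin with the standard Nash argument. Fix $r\ge1$ and put
$\delta=1/(16\Delta^2r^2)$. By the second fact and Cheeger's inequality,
$\langle g,(I-W)g\rangle\ge\delta\|g\|_2^2$ whenever $g\ge0$ is supported on at most $\vol(r)/2$ vertices.
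If $f$ is a probability vector, this applies to $g=(f-2/\vol(r))_+$. Truncation does not increase the
Dirichlet form, and $\|g\|_2^2\ge\|f\|_2^2-4/\vol(r)$. Thus
\[
 \|Wf\|_2^2\le\langle f,Wf\rangle\le\|f\|_2^2-\delta\big(\|f\|_2^2-4/\vol(r)\big).
\]
Iterating gives $W^{2n}(x,x)\le4/\vol(r)+e^{-\delta n}$. Also $(A/\Delta)^{2n}(x,x)\le2W^{2n}(x,x)$, by
the binomial theorem and because return probabilities decrease along even times.

The matrices that count non-backtracking paths have generating function $(1-u^2)(I-uA+qu^2I)^{-1}$.
So $p_t=f_t(A)$ for a polynomial $f_t$ with $|f_t(\lambda)|\le2t(\rho/q)^t$, where $\rho$ is the larger
modulus of the roots of $z^2-\lambda z+q$. For $|\lambda|\le\Delta$, either $\rho=\sqrt q$ or
$\rho\le|\lambda|-1\le q|\lambda|/\Delta$. By Cauchy--Schwarz and transitivity,
$p_t(x,y)\le|f_t|(A)(x,x)$. With $n=\lfloor t/2\rfloor$, we conclude that
\[
 p_t(x,y)\le2t\big(q^{-t/2}+8/\vol(r)+2e^{-\delta n}\big).
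\]
Take $s=\lceil t^{1/5}\rceil$ and $r=3^is$ with $i=\lfloor\frac1{20}\log_3t\rfloor$, and sum this bound over
a ball of radius $s$. We have $\vol(s)\le(\Delta+1)^s$ and $\delta n=\Omega(\sqrt t/\Delta^2)$, so the first
and third terms contribute less than any power of $t$. By the first fact with $K=3^{280}$, we have
$\vol(s)/\vol(r)\le K^{-i}\le Kt^{-14}$.
\end{proof}

\begin{lemma}\label{lem:lattice-spread}
On $\Z^d$ with $d\ge2$, $p_t(x,y)\le3/q^2$ for all $t\ge2$. For each $j$ there is $C_j$, independent of $d$,
such that $p_t(x,y)\le C_jd^{-j}$ for all $t\ge2j$.
\end{lemma}

\begin{proof}
Conditioning on all but the last $s$ steps gives $\sup p_t\le\frac32\sup p_s$ for $t\ge s$. At most two
non-backtracking paths of length $2$ join $x$ to $y$. If a path of length $2j$ joins them, then they differ
in at most $2j$ coordinates, and the path uses at most $j$ other coordinates, since it must use each of
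those twice. So there are at most $d^j(6j)^{2j}$ such paths, each of probability at most $q^{-2j}$.
\end{proof}

\section{Overlaps of paths on transitive graphs}

Until Section~\ref{sec:poly}, $G$ is transitive with superpolynomial growth, so its degree $\Delta$ is at
least $3$. Let $\mu_n$ be the law of the path obtained by applying Lemma~\ref{lem:untangle} to the first
$n$ steps of a non-backtracking walk from $o$.

It is enough to bound $\calE_w(\mu_n)$ uniformly in $n$. Indeed, Lemma~\ref{lem:spread} shows that the
length of the path tends to infinity in probability. Along a subsequence, the laws of all initial segments
converge to those of a law $\mu$ on infinite self-avoiding paths. The bound holds for initial segments, and
it passes to $\mu$ by monotone convergence.

To bound $\calE_w(\mu_n)$, we condition on one of the two paths. So fix a tangle-free path $\gamma$, write
$\psi=\psi_\gamma$, let $X$ be a non-backtracking walk with natural filtration $(\calG_t)$, and put
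\[
 R_t=1_{\{X_tX_{t+1}\text{ is an edge of }\gamma\}}+\eps\psi(X_t)\le2\psi(X_t).
\]
By Lemma~\ref{lem:untangle}, it suffices to bound $\E w^{-\sum_tR_t}$ uniformly in $\gamma$.

A vertex of $\gamma$ within distance $t^{1/5}$ of $X_t$ lies in $B_{2t}(X_0)$. Hence for $t\ge1$,
Lemma~\ref{lem:spread} gives
\begin{equation}\label{eq:escape}
 \E_x\psi(X_t)\le M^{10}t^{-2}+\Phi(2t)\,C(\Delta)\,t^{-13}\le C(\Delta,\eps,M)\,t^{-2}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:paths}(a) for superpolynomial growth}

Take $\eps=M=1$. By~\eqref{eq:escape}, Lemma~\ref{lem:khas} applies to the process $2\psi(X_t)$ with some
$K=K(\Delta)$. So $\calE_w(\mu_n)\le2$ for $w=e^{-1/(2K)}$. \qed

\subsection{Proof of Theorem~\ref{thm:paths}(b)}

Let $a=\log(1/w)<\log q$. Define $b>1$ by $ab^2=\log q$, and let $b'=b/(b-1)$. We first treat time
intervals in which the walk sees a tree. The point is that the bound does not depend on their length.

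\begin{lemma}\label{lem:tree}
There are $\eps$, $M$ and $B\ge1$, depending only on $\Delta$ and $w$, such that for every $T\ge1$, if the
girth exceeds $4(M+T)+1$ then for all $s$,
\[
 \E\Big[\exp\Big(ab\sum_{s\le t<s+2T}R_t\Big)\ \Big|\ \calG_s\Big]\le B.
\]
\end{lemma}

\begin{proof}
At the cost of a factor $3/2$, we may take $s=0$ and start from an arbitrary vertex $x$. Call a step a
\emph{hit} if it uses an edge of $\gamma$, and let $H(t)$ be the number of hits among the first $t$ steps.

The ball $B_{2M}(x)$ induces a tree. Call the maximal subpaths of $\gamma$ in this ball \emph{strands}.
A strand that meets $B_M(x)$ either is all of $\gamma$ or has at least $M$ vertices. Since
$\Phi(2M)\le5^{11}(1+1/\eps)M$, there are at most $k=\lceil5^{11}(1+1/\eps)\rceil$ such strands.
Two self-avoiding paths in a tree meet in a connected set, so the hits among the first $M$ steps form at
most $k$ intervals. There are at most $(M+1)^{2k}$ sets $I$ of this form. Any step is a hit with conditional
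probability at most $2/q$, and at most $1/q$ if the previous step was a hit. So all steps in $I$ are hits
with probability at most $2^kq^{-|I|}$. This gives
\[
 \E_xq^{H(M)}\le2^k(M+1)^{2k}=:e^{\zeta M},
\]
where $\zeta\to0$ as $M\to\infty$ with $\eps$ fixed. The same argument applies to any $M$ consecutive steps,
given the past. Therefore $\E_xq^{H(t)}\le e^{\zeta(t+M)}$ for all $t$.

Let $\tau$ be the last $t<2T$ with $\dist(X_t,\gamma)\le t/2$, or $0$ if there is none. For $\tau<t<2T$ we
have $R_t\le(1+t/(2M))^{-10}$, and so
\[
 \sum_{t<2T}R_t\le H(\tau+1)+\eps(\tau+1)+M.
\]
For $t<2T$, the girth assumption gives $p_t\le q^{-t}$. A ball of radius $t/2$ has at most $3q^{t/2}$
vertices, so $\P_x[\tau=t]\le3\Phi(2t)q^{-t/2}$. By H\"older's inequality, the expectation that we want is at
most
\[
 \sum_{t\ge0}e^{ab(\eps(t+1)+M)}\,e^{\zeta(t+1+M)/b}\,\big(3\Phi(2t)q^{-t/2}\big)^{1/b'}.
\]
Choose $\eps$, and then $M$, so that $ab\eps+\zeta<(\log q)/(2b')$. Then the series converges.
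\end{proof}

We now apply Lemma~\ref{lem:blocks} with $\calF_j=\calG_{jT}$ and
$F_j=\exp(a\sum_{jT\le t<(j+1)T}R_t)-1$. Its first hypothesis follows from Lemma~\ref{lem:tree}.
For the third, write
\[
 F_i=\sum_{iT\le t<(i+1)T}(e^{aR_t}-1)\exp\Big(a\sum_{t<s<(i+1)T}R_s\Big).
\]
Given $\calG_{t+1}$, the last factor has mean at most $B$. Also $e^{aR_t}-1\le2ae^{2a}\psi(X_t)$.
By~\eqref{eq:escape}, it follows that $\sum_{i>j}\E[F_i\mid\calF_j]\le C'/T$, where $C'$ depends only on
$\Delta$ and $w$.

For the second hypothesis, let $\varphi=\E[F_{j+1}\mid\calF_{j+1}]$. We know that $\varphi\le B$ and
$\E[\varphi\mid\calF_j]\le C'/T$. By H\"older's inequality and Lemma~\ref{lem:tree},
\[
 \E[F_jF_{j+1}\mid\calF_j]=\E[F_j\varphi\mid\calF_j]\le B^{1/b}\big(B^{b'-1}C'/T\big)^{1/b'}.
\]
Choose $T$ so that both bounds are at most $1/(8B)$, and put $g_0=4(M+T)+2$. Then Lemma~\ref{lem:blocks}
gives $\calE_w(\mu_n)\le8B$. \qed

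\subsection{Proof of Theorem~\ref{thm:paths}(a) for polynomial growth}\label{sec:poly}

This case uses the constructions of~\cite{BPP,BS}, and we include it for completeness. By the theorems of
Gromov~\cite{Gromov} and Trofimov~\cite{Trofimov}, $G$ is quasi-isometric to a finitely generated
torsion-free nilpotent group. If that group is abelian, then it contains $\Z^3$, by transience. Otherwise it
contains the integer Heisenberg group, generated by a non-central element of the second center and an
element that does not commute with it. So for one of these two groups $\Gamma$ there is a Lipschitz map
$f:\Gamma\to V$, taking the identity to $o$, such that a bound on $\dist(f(x),f(y))$ implies a bound on
$\dist(x,y)$.

In both cases there are a homomorphism $h:\Gamma\to\Z$ and a process $W_n$ with bounded steps, started at
the identity, such that
\[
 h(W_n)=n,\qquad \P[W_{n+k}=x\mid W_0,\dots,W_n]\le Ck^{-3/2}.
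\]
On $\Z^3$, use~\cite[Theorem 1.4]{BPP}, which provides a nearest-neighbor process on $\Z$ whose position
$k$ steps ahead has conditional atoms $O(k^{-3/4})$. Take two independent copies, together with the time.
On the Heisenberg group, multiply independent uniform choices of the two generators. A product of $k$ of
them determines the sum of the positions at which the first generator occurs, and this sum has atoms
$O(k^{-3/2})$~\cite{SS}.

Join the points $f(W_n)$ by geodesics and erase loops. For two independent copies, the overlap is at most a
constant times the number of $n$ for which $W_n$ is within a bounded distance of some $W'_{n'}$.
Applying $h$ shows that $|n-n'|$ is then bounded, and hence so is $\dist(W_n,W_n')$. Given $W'$,
Lemma~\ref{lem:khas} bounds an exponential moment of the number of such $n$. \qed

\section{Overlaps of paths on the lattice}

It remains to prove Theorem~\ref{thm:paths}(c). Throughout this section $d$ is large, $q=2d-1$, and
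$m=\lceil d^2\log d\rceil$. Constants do not depend on $d$ unless this is indicated.
The \emph{level} of $x\in\Z^d$ is $h(x)=x_1+\dots+x_d$.

\subsection{Tangle-free bridges}

\begin{definition}
Let $\omega$ be a non-backtracking path of length $m$. A step is a \emph{repeat} if it changes the same
coordinate as one of the previous $60$ steps. In this section, $\omega$ is \emph{tangle-free} if it has at
most $240m/q$ repeats and $\dist(\omega_s,\omega_t)>15$ whenever $|s-t|\ge60$. It is a \emph{bridge} of
height $L$ if $h(\omega_0)\le h(\omega_t)\le h(\omega_m)=h(\omega_0)+L$ for all $t$.
\end{definition}

Bridges are a classical device in the study of self-avoiding walks~\cite{HW}.

\begin{lemma}\label{lem:bridge}
For some $L\ge1$, the first $m$ steps of the non-backtracking walk form a tangle-free bridge of height $L$
with probability at least $d^{-7}$.
\end{lemma}

\begin{proof}
Each step is a repeat with conditional probability at most $120/q$. So there are too many repeats with
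probability $e^{-\Omega(m/q)}$. By Lemma~\ref{lem:lattice-spread}, the distance condition fails with
probability at most $m^2(2d+1)^{15}C_{30}d^{-30}=O(d^{-10})$.

The increments of the level form a stationary Markov chain on $\{1,-1\}$ that keeps its sign with
probability $d/q>1/2$. Its law is invariant under reversal and under negation. It is a ferromagnetic Ising
chain, so it satisfies the FKG inequality. Let $u$ be the probability that the first $m$ partial sums are
non-negative. A walk of length $2m$ attains its lowest level at some time, and at least $m$ of its steps lie
on one side of that time. Hence $(2m+1)u\ge1$. Being a bridge is the intersection of two increasing events of
probability $u$, so it has probability at least $(2m+1)^{-2}$. Now discard the tangled paths and choose the
most likely of the $m$ possible heights.
\end{proof}

An \emph{erasure} $\bar\omega$ of $\omega$ is a subsequence of its steps that forms a self-avoiding path from
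$\omega_0$ to $\omega_m$. Loop erasure gives one, and what follows holds for any rule for choosing it.

A \emph{chord} of a self-avoiding path $\gamma$ is an edge of $\Z^d$ that joins two vertices of $\gamma$ but
is not an edge of $\gamma$. For vertices $x,y$ of $\gamma$, define
\[
 g_1(x,y)=\frac{1_{\{xy\text{ is a chord}\}}}q,\qquad g_t(x,y)=\frac32p_t(x,y)\quad(t\ge2),\qquad
 a(x)=\sum_{t=1}^m\sum_{y\in\gamma}g_t(x,y),
\]
and let $a(\gamma)=\sum_{x\in\gamma}a(x)$. This measures how easily a walk can leave $\gamma$ and rejoin it.

\begin{lemma}\label{lem:a}
If $\gamma$ is an erasure of a tangle-free path $\omega$, then $a(\gamma)=O(\log d)$.
\end{lemma}

\begin{proof}
Each vertex of $\gamma$ has at most $120$ vertices of $\gamma$ within distance $15$. By
Lemma~\ref{lem:lattice-spread}, the terms with $2\le t\le15$ thus contribute $O(m/d^2)$, and those with
$t\ge16$ contribute $O(m^3d^{-8})$.

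For every chord $xy$ there are times $s,t$ with $|s-t|\ge2$, $\omega_s=x$ and $\omega_t=y$. Otherwise, since
$\omega$ does not backtrack, $x$ and $y$ would each be visited once, at consecutive times, and the erasure
would have to use the step between them. As $\omega$ is tangle-free, $|s-t|<60$. As $x$ and $y$ are adjacent,
some step between these times is a repeat. Each repeat accounts for at most $60^2$ chords, so the terms with
$t=1$ also contribute $O(m/d^2)$.
\end{proof}

\subsection{Decomposition into runs}

\begin{lemma}\label{lem:runs}
Let $\gamma$ be a self-avoiding path of length at most $m$, and put $Q=2m^2(m+1)e^{8a(\gamma)}$. Let $H$ be
the overlap of $\gamma$ with an erasure of $(X_0,\dots,X_m)$. Then
\begin{equation}\label{eq:total}
 \sum_{x\in\Z^d}\E_x[q^H;H\ge1]\le Q .
\end{equation}
Moreover, for all $x,y$ and all integers $1\le j\le m/8$,
\begin{equation}\label{eq:pinned}
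 \E_x\big[q^H;\ H\le m/(8j),\ X_m=y\big]\le\tfrac32C_jd^{-j}(1+Q)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Mark the $H$ steps that are kept in the erasure and use an edge of $\gamma$. A \emph{run} is a maximal
interval of marked steps. The runs trace edge-disjoint directed subpaths of $\gamma$. Suppose that there are
$k\ge1$ runs, that the $i$th goes from $y_i$ to $x_i$, that the first begins at time $t_0$, and that
$t_i\ge1$ steps separate the $i$th run from the next. We call these data a \emph{pattern}, and give it the
weight
\[
 \prod_{i=1}^{k-1}g_{t_i}(x_i,y_{i+1}).
\]
If $t_i=1$, then the separating step lies between two kept steps, so it is kept too. It is unmarked, so it is
a chord. Each marked step has conditional probability at most $1/q$, which cancels the factor $q^H$.
Hence a pattern contributes to $\E_x[q^H;H\ge1]$ at most $p_{t_0}(x,y_1)$ times its weight. Since
$\sum_xp_{t_0}(x,y_1)=1$, the bound~\eqref{eq:total} will follow once we show that all patterns together have
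weight at most $Q$.

Let the \emph{size} of a run be the sum of $a$ over its vertices other than the first. Because the runs are
edge-disjoint, their sizes add up to at most $2a(\gamma)$. So we can only increase the weight of a pattern by
multiplying it by $e^{8a(\gamma)}\prod_{i<k}e^{-4\,\mathrm{size}_i}$. Having done so, we drop the disjointness
constraint and sum freely. Fix $i<k$ and $y_i$. The sum over $t_i$ and $y_{i+1}$ gives $a(x_i)$. If
$z_1,z_2,\dots$ are the vertices that follow $y_i$ in one direction along $\gamma$, then
\[
 \sum_{l\ge1}a(z_l)\,e^{-4(a(z_1)+\dots+a(z_l))}\le\int_0^\infty e^{-4s}\,ds=\frac14 .
\]
There are two directions, so each $i<k$ contributes a factor of at most $1/2$. There are at most $m(m+1)$
choices of $(t_0,y_1)$ and at most $m$ choices of $x_k$. Summing over $k$ gives $Q$.

If $H\le m/(8j)$, then the $m-H$ unmarked steps form at most $H+1$ intervals, and one of these has length at
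least $2j$. Cut at the first such interval. The runs before it and the runs after it form two patterns,
either of which may be empty. Together with $x$ and $y$, they determine the interval and the positions of the
walk at both of its ends. Crossing the interval has conditional probability at most $\frac32C_jd^{-j}$.
Bounding the other steps as before and summing over the two patterns gives~\eqref{eq:pinned}.
\end{proof}

\subsection{Chains of bridges}

Let $\nu$ be the law of $m$ steps of the walk from $0$, conditioned on the event in Lemma~\ref{lem:bridge}.
It is invariant under permutations of the coordinates. In this subsection $\nu'$ is any probability measure
with $\frac12\nu\le\nu'\le\frac32\nu$. It has density at most $d^8$ with respect to $\P_0$.

A \emph{chain} is obtained by drawing independent bridges from $\nu'$ and placing their erasures end to end.
Write $S_k$ for the displacement after $k$ bridges. Bridge number $i=0,1,\dots$ stays between the levels $iL$
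and $(i+1)L$, and every edge joins two consecutive levels. So a chain is a trail. For the same reason, the
overlap of two independent chains from the same point is $\sum_iH_i$, where $H_i$ is the overlap of their
$i$th pieces. Put $F_i=w^{-H_i}-1$.

\begin{lemma}\label{lem:chain}
There are constants $c_0$ and $A$ such that if $w=(1+c_0/d^2)/q$ and $d$ is large, then
$\E\prod_i(1+2F_i)\le16d^A$. The same holds for two chains that are laid backwards from a common endpoint.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:a}, there is an integer $A$ such that $d^8(1+Q)\le d^A$ whenever $\gamma$ is an erasure of
a tangle-free path. Set $j=6A+4$ and $c_0=16j^2$. Let $\calF_i$ be generated by the first $i$ bridges of both
chains, and let $O_i=S_i'-S_i$ be their offset. Write $\E[F_i\mid\calF_i]=f(O_i)$. Conditioning on the bridge
of the first chain and applying~\eqref{eq:total} gives
\begin{equation}\label{eq:f}
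 \sum_zf(z)\le d^A.
\end{equation}
If $H>m/(8j)$, then $w^{-H}\le q^H\exp(-c_0m/(16jd^2))\le q^Hd^{-j}$. We use~\eqref{eq:total} in this case
and~\eqref{eq:pinned} in the other. This gives, for every $z$,
\begin{equation}\label{eq:eta}
 \E[w^{-H_i};O_{i+1}=z\mid\calF_i]\le\eta_0,\qquad\text{where }\eta_0=(2C_j+1)\,d^{2A-j}.
\end{equation}
By~\eqref{eq:f} and~\eqref{eq:eta}, $\E[F_iF_{i+1}\mid\calF_i]\le\eta_0d^A$.

Next we claim that for $k\ge1$,
\begin{equation}\label{eq:atoms}
 \sup_y\P[S_k=y]\le\min\{\eta_0,\ 8d^2/k^2\}.
\end{equation}
The first bound follows from Lemma~\ref{lem:lattice-spread} and the density bound on $\nu'$. In particular,
under $\nu$ the displacement $D$ of a bridge, which has level $L$, has all of its coordinates equal with
probability at most $1/2$. In any other vector, at least $d-1$ pairs of coordinates differ. So
$\nu[D_1\ne D_2]\ge1/d$.

Since $\nu'\ge\nu/2$, we may generate each bridge by tossing a fair coin and drawing from $\nu$ on heads.
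On heads, we may also exchange coordinates $2l-1$ and $2l$ with probability $1/2$, independently for
$l=1,\dots,4$. Let $n_l$ be the number of the first $k$ bridges that have heads and $D_{2l-1}\ne D_{2l}$.
It is binomial, with success probability at least $1/(2d)$. Given everything except the exchanges, the four
coordinate differences of $S_k$ are independent. The $l$th is a constant plus a sum of $n_l$ non-zero terms
with independent uniform signs. By the Erd\H{o}s--Littlewood--Offord inequality, its atoms are at most
$(n_l+1)^{-1/2}$. H\"older's inequality now gives $\P[S_k=y]\le\E(n_1+1)^{-2}\le8d^2/k^2$, which
proves~\eqref{eq:atoms}.

By~\eqref{eq:f} and~\eqref{eq:atoms},
\[
 \sum_{k\ge1}\E[F_{i+k}\mid\calF_i]\le d^A\sum_{k\ge1}\min\{\eta_0,8d^2/k^2\}
 \le10d^{A+1}\sqrt{\eta_0}=O(d^{-A-1}).
\]
For large $d$, Lemma~\ref{lem:blocks} therefore applies to $2F_i$ with $B=2d^A$.

Finally, reversing a non-backtracking walk preserves its law up to translation. Reversal also takes erasures
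to erasures and does not change $a(\gamma)$. So the same proof applies backwards.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:paths}(c)}

We now fix $d$. From here on, constants may depend on $d$, but not on $\nu'$ or on the number of bridges.
Under $\nu$, the displacement $D$ is not constant and its law is invariant under permutations. Hence its
covariance $\Sigma$ is a positive multiple of the identity on the hyperplane $\{h=0\}$. A sum of $k$
independent copies of a lattice vector whose covariance has rank $d-1$ has atoms $O(k^{-(d-1)/2})$;
see~\cite[Section 7]{Spitzer}. Conditioning on the coin tosses and on the bridges with tails extends this to
$\nu'$:
\begin{equation}\label{eq:llt}
 \sup_y\P[S_k=y]\le C(k+1)^{-(d-1)/2}.
\end{equation}

\begin{lemma}\label{lem:two-ends}
For two independent chains of $N\ge1$ bridges from $0$, and every $v$,
\[
 \E\big[w^{-\sum_{i<N}H_i};\ S_N=S_N'=v\big]\le C'N^{-(d-1)}.
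\]
\end{lemma}

\begin{proof}
Expand $\prod_{i<N}(1+F_i)$ as a sum over subsets $J$ of $\{0,\dots,N-1\}$. For each $J$, fix a longest
interval (possibly empty) in its complement. Its length $\ell$ satisfies $\ell+1\ge(N+1)/(|J|+1)$. Let $J^-$
and $J^+$ be the parts of $J$ before and after this interval.

Condition on the bridges of both chains outside the interval. The factors indexed by $J^-$ are determined by
the earlier bridges. On the event $S_N=S_N'=v$, those indexed by $J^+$ agree with the factors $\tilde F_i$
obtained by laying the later bridges backwards from $v$. By~\eqref{eq:llt}, this event has conditional
probability at most $C^2(\ell+1)^{-(d-1)}\le C''2^{|J|}N^{-(d-1)}$. So the term indexed by $J$ is at most
\[
 C''N^{-(d-1)}\ \E\prod_{i\in J^-}(2F_i)\ \E\prod_{i\in J^+}(2\tilde F_i).
\]
Now sum over $J^-$ and $J^+$ separately, using Lemma~\ref{lem:chain}.
\end{proof}

To reach many endpoints, we vary the drift. Let $\bar D$ be the mean of $D$ under $\nu$. For $\xi$ with
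$h(\xi)=0$ and $\|\xi\|_2\le1/(4m)$, let $\nu_\xi$ have density $1+\langle\xi,D-\bar D\rangle$ with respect to
$\nu$. This is an admissible choice of $\nu'$, and under it $\E S_N=N(\bar D+\Sigma\xi)$. For each $N$, we can
therefore choose a grid of $\Theta(N^{(d-1)/2})$ values of $\xi$ whose means $\E S_N$ are at Euclidean distance
more than $4m\sqrt N$ from each other.

Fix $N$ and one such $\xi$. By Chebyshev's inequality, $S_N$ is within $2m\sqrt N$ of its mean with
probability at least $3/4$. This region contains $O(N^{(d-1)/2})$ lattice points of level $NL$. Call one of
them \emph{good} if its probability is at least $c_1N^{-(d-1)/2}$. For a small enough constant $c_1>0$, the
good points have total probability at least $1/2$. By~\eqref{eq:llt}, there are $\Omega(N^{(d-1)/2})$ of them.

Let $U$ be the set of all good points for $1\le N\le n/m$ and all $\xi$ in the corresponding grids. The regions
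for different pairs $(N,\xi)$ are disjoint, so $|U|=\Omega(n^d)$. For $v\in U$, let $\mu_v$ be the law of the
corresponding chain of $N$ bridges, conditioned on $S_N=v$. The chain has at most $Nm\le n$ steps, so it stays
in $\Lambda_n$. By Lemma~\ref{lem:two-ends}, $\calE_w(\mu_v)\le C'/c_1^2$.

Finally, the support of $\nu$ does not depend on $n$. For each of the polynomially many pairs $(N,\xi)$, the
probabilities $\P[S_N=v]$ and the weighted sums over chains from $0$ to $v$ are obtained by $N$ multiplications
by a transfer matrix indexed by $\Lambda_n$. This proves the claim about the running time, and completes the
proof of Theorem~\ref{thm:paths}. \qed

\end{document}
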